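# An infinite group all of whose ergodic actions are mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinite discrete groups with the Howe–Moore property. Every ergodic probability-preserving action of such a group is mixing. The examples are finitely generated, simple and Kazhdan, and every non-elementary torsion-free hyperbolic group maps onto one of them. Their matrix coefficients satisfy a uniform decay bound over all unitary representations without invariant vectors.

## 1. Introduction

Answering a question of Bergelson, Ryzhikov [Ry] proved that for every set M ⊂ ℕ of density zero there is a rigid transformation that mixes along M. He stated the analogue for ℤⁿ and left general groups as a problem; see also [AA]. Behind this problem lies a more basic one:

> Does every countably infinite group have an ergodic probability-preserving action that is not mixing?

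The relation between ergodicity and mixing for general groups was studied by Schmidt [Sc] and by Bergelson and Rosenblatt [BR]. For a second countable locally compact group, all ergodic actions are mixing exactly when the group has the *Howe–Moore property*: the coefficients of every unitary representation without nonzero invariant vectors vanish at infinity [CCLTV, Proposition 1.1].

The known non-compact examples are simple Lie and algebraic groups [HM], groups acting on trees [LM, BM] and, most recently, groups acting on buildings [CT]. None is discrete. Cluckers, Cornulier, Louvet, Tessera and Valette [CCLTV, §3] showed that an infinite discrete example would be finitely generated with all proper subgroups finite. Olshanskii [Ol] constructed groups with this subgroup structure, and Osin and Sonkin [OS] constructed periodic groups that are uniformly Kazhdan. To my knowledge, the existence of an infinite discrete Howe–Moore group has remained open.

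**Theorem 1.** *Every non-elementary torsion-free hyperbolic group has an infinite quotient G with property (T) such that the following holds. For each ε > 0 there is n(ε) such that, for every unitary representation π of G without nonzero invariant vectors and all unit vectors ξ, η, the set*
$$\{g\in G:\ |\langle\pi(g)\xi,\eta\rangle|\ge\varepsilon\}$$
*is covered by n(ε) cosets of finite subgroups. In particular this set is finite, so G has the Howe–Moore property.*

Finite subgroups K must appear in the statement, as the representations ℓ²(G/K) show.

**Corollary 2.** *The groups G we construct have the following properties.*

1. *Every ergodic probability-preserving action is mixing.*
2. *Mixing along any one infinite subset of G implies mixing, and only trivial actions are rigid. Thus Ryzhikov's theorem fails in G for every infinite set M.*
3. *G has no infinite Sidon set, that is, no infinite subset on which every bounded function is the restriction of a matrix coefficient.*
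4. *G is simple.*

**Outline.** The group is a direct limit of hyperbolic groups. Sections 3 and 4 show that a measure which is not concentrated has small norm in the *regular* representation, with constants independent of the stage. Section 5 passes to a quotient in which finitely many such measures have small norm in *every* representation without invariant vectors. It combines Dehn filling with Gromov's idea of mapping randomly labelled expanders into a hyperbolic group [Gr]. Section 6 iterates these steps and shows that every weak limit Q of operators π(g) satisfies QQ\*Q = 0.

## 2. Preliminaries

A *measure* is a finitely supported probability measure, and μ_S is the uniform measure on S. A *translate* of a set Z is a set xZy. *Elementary* means finite or virtually cyclic. For a measure μ on Γ and a set B ⊂ Γ, put:

- ρ_Γ(μ) = ‖λ_Γ(μ)‖, where λ_Γ is the regular representation;
- σ_Γ(μ) = sup ‖π(μ)‖, over unitary π without nonzero invariant vectors;
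- κ(μ) = the largest mass of a translate of an elementary subgroup;
- κ_B(μ) = the largest mass of a translate of B or of an elementary subgroup.

These quantities are invariant under translation, and σ does not increase on passing to a quotient. We write s ≼ t if s ≤ Ctᶜ for **absolute** constants C ≥ 1 and 0 < c ≤ 1.

### Hyperbolic geometry

We take δ ≥ 1 so that both the thin-triangle and the four-point conditions hold. The symbol O(δ) denotes an absolute multiple of δ, and (x|y)_o is the Gromov product. We use the following standard facts [GH].

- **(H1)** An isometry moving x and y by at most s moves every point of [x,y] by O(s+δ).
- **(H2)** Suppose also that s/δ is large and d(x,y) ≥ 50s. On the part of [x,y] at distance at least 2s from the ends, the isometry agrees up to O(δ) with a translation of length at most 2s.
- **(H3)** A finite group of isometries moves some vertex by O(δ).
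- **(H4)** There is an integer Λ = O(δ) with the following property. Suppose a bi-infinite sequence has d(p_i,p_{i+1}) ≥ Λ and (p_{i−1}|p_{i+1})_{p_i} ≤ 2δ. Then it is a quasigeodesic, and its points lie in order within O(δ) of a geodesic line. We call it a *chain*. We take Λ/δ large compared with the other absolute constants.

A non-elementary hyperbolic group is *admissible* if:

- it has no involutions;
- nontrivial torsion elements have finite centralizers;
- two finite subgroups that intersect nontrivially generate a finite subgroup.

In such a group every u ≠ 1 lies in a unique maximal elementary subgroup E(u), which is malnormal and is finite or infinite cyclic. Indeed, the first two conditions force infinite elementary subgroups to be cyclic. The last two force maximal finite subgroups to be self-normalizing and to meet trivially. If H is admissible and F is free of finite rank, then H∗F is admissible.

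### Dehn filling

A family (P_α) of subgroups is *malnormal* if P_α ∩ gP_βg⁻¹ ≠ 1 implies α = β and g ∈ P_α. Let L be admissible and let 𝒫 be a finite malnormal family of nontrivial quasiconvex free subgroups. Then L is hyperbolic relative to 𝒫 [Bo, Theorem 7.11].

The *cusped graph* X of [GM] is a Cayley graph of L with a combinatorial horoball attached along each coset of each P ∈ 𝒫. It is locally finite and hyperbolic, and L acts freely on its vertices. Let o be the identity vertex. The *depth* of a vertex is its distance from Lo. An element moving a vertex of depth greater than s by at most s preserves its horoball, so it lies in a conjugate of some P.

A *filling* is a quotient L̄ = L/K, where K is normally generated by subgroups K_P ⊲ P. It is *odd* if every P/K_P has finite odd order. A statement holds for *deep* fillings if it holds whenever the K_P avoid a suitable finite subset of L∖{1}. Bars denote images in L̄. For deep odd fillings:

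- **(F1)** L̄ is hyperbolic, P̄ = P/K_P, and any prescribed finite subset of L injects into L̄ [Os, Theorem 1.1 and Corollary 1.2].
- **(F2)** X̄ = K\X is the cusped graph of L̄, up to loops and multiple edges. For any prescribed r, balls of radius r about vertices of depth at most r map isometrically onto balls of X̄.
- **(F3)** X and X̄ are δ-hyperbolic, with δ independent of the filling.

Fact (F2) follows from (F1) and local finiteness. Fact (F3) is [AGM, Proposition 2.3]. It also follows, with torsion allowed, from the local-to-global theorem for hyperbolicity [Co, Appendix A]. Indeed, each ball of a fixed large radius in X̄ is a ball of X or of a combinatorial horoball. Moreover π₁(X̄) is normally generated by loops of bounded length, since the loops representing K_P can be pushed into horoballs.

**Lemma 2.1.** *For every s there is Δ with the following property. The elements of L that move two given vertices of X at distance at least Δ by at most s all lie in one infinite cyclic subgroup, or in one conjugate of a member of 𝒫. The family 𝒫 may be empty.*

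*For deep odd fillings the same holds in X̄, with Δ independent of the filling and with the conclusion that the elements lie in one elementary subgroup.*

*Proof.* Let Σ be the set of these elements. By (H1) they move each vertex of the connecting geodesic by at most some s′ = O(s+δ). If one such vertex has depth greater than s′, we are done.

Otherwise each vertex is within s′ of a point g_i o, and g_i⁻¹Σg_i lies in a fixed finite set. So there are boundedly many maps u ↦ g_i⁻¹ug_i on Σ. For Δ large, the centralizer of Σ is therefore larger than every finite subgroup of L. Let c ≠ 1 belong to it. Then E(u) = E(c) for every u ∈ Σ∖{1}, and this group contains the centralizer, so it is infinite cyclic.

In X̄, consider a subsegment of length Δ(s′). Either it has a vertex of depth greater than s′, or by (F2) it lifts to X together with Σ. ∎

## 3. Norms in the regular representation

Let f, f′ be nonnegative unit vectors in ℓ²(Γ). For Ω ⊂ Γⁿ put
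$$W(\Omega)=\sum_g\mu(g)\sum_{a\in\Omega}\prod_{i=1}^n f(a_i)f'(ga_i).$$
Jensen's inequality gives ⟨λ(μ)f,f′⟩ⁿ ≤ W(Γⁿ). For any partition {1,…,n} = I ⊔ J,
$$W(\Omega)^2\le\sup_{a\in\Gamma^I,\ b\in\Gamma^J}\mu\{g:(a,g^{-1}b)\in\Omega\}.\tag{1}$$
Indeed, by Cauchy–Schwarz the square of the inner sum is at most
$$\sum_{a\in\Omega}\prod_{i\in I}f(a_i)^2\prod_{j\in J}f'(ga_j)^2 .$$
Substitute b_j = ga_j and average over g.

**Proposition 3.1.** *There is an absolute constant C₀ with the following property. Let an admissible group Γ act on a δ-hyperbolic graph. Suppose that, for any two vertices at distance at least Δ, the elements moving both by at most C₀δ lie in one elementary subgroup. Then, for some R = O(Δ+δ) and all μ,*
$$\rho_\Gamma(\mu)\preccurlyeq\max\Big(\kappa(\mu),\ \sup_{x,y}\mu\{g:d(gx,y)\le R\}\Big).$$

*Proof.* A *centre* of a triple is a point within δ of the three sides of a geodesic triangle on it. Centres are unique up to O(δ). Put r = 211. Call (x₁,…,x_r) a *comb* if there are points z₂,…,z_{r−1}, in this order on a geodesic and not necessarily distinct, such that the centres of (x_h,x_i,x_j) lie within C₁δ of z_i whenever h < i < j.

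For a suitable absolute C₁, any n = 2ʳ points contain a comb in some order. By tree approximation it suffices to check this for n leaves of a rooted tree, allowing edges of length zero. At the first branch point, choose x₁ in the branch with fewest leaves and discard that branch. At least half the leaves remain, and we repeat.

Fix a vertex o, and let Ω ⊂ Γʳ consist of the tuples whose orbit points form a comb. Summing out the unused coordinates gives W(Γⁿ) ≤ nʳW(Ω). Apply (1) with I the odd and J the even indices. It remains to prove that each set
$$Z=\{g:\ (a_1o,\ g^{-1}b_2o,\ a_3o,\dots,a_ro)\text{ is a comb}\}$$
lies in an elementary coset or in a set {g : d(gx,y) ≤ R}.

For 3 ≤ i ≤ 209, let p_i be a centre of (a_{i−2}o, a_i o, a_{i+2}o) if i is odd, and of (b_{i−2}o, b_i o, b_{i+2}o) if i is even. These points do not depend on g. For g ∈ Z, the points
$$p_3,\ g^{-1}p_4,\ p_5,\ \dots,\ g^{-1}p_{208},\ p_{209}$$
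lie in this order along [p₃,p₂₀₉], up to O(δ). Let τ be the minimum of d(p_{j−1},p_{j+1}) over even j.

Suppose τ ≤ Δ + C₂δ, with C₂ a large absolute constant. For the minimizing j we have d(gp_{j−1},p_j) ≤ τ + O(δ) for all g ∈ Z, as required.

Now suppose τ > Δ + C₂δ, and let g, g′ ∈ Z. For the minimizing j, the positions of g⁻¹p_j and g′⁻¹p_j along [p₃,p₂₀₉] differ by at most τ + O(δ). The same then holds for all even j, because the spacings of the points g⁻¹p_j do not depend on g. So every element of ZZ⁻¹ moves p₄ and p₂₀₈ by at most 2τ, while d(p₄,p₂₀₈) ≥ 100τ.

We finish with the usual commutator argument. Let u, v ∈ ZZ⁻¹ with u ≠ 1, and put c = [u,v]. By (H2), the elements c, ucu⁻¹ and vcv⁻¹ move the middle third of [p₄,p₂₀₈] by O(δ). This determines C₀, and the three elements lie in one elementary subgroup. If c ≠ 1, malnormality of E(c) gives u, v ∈ E(c). If c = 1, then v centralizes u. In both cases v ∈ E(u). So Z lies in a coset of E(u). ∎

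**Lemma 3.2.** *Let B, D ⊂ Γ. Suppose ρ ≼ κ_D for all measures, and ρ ≼ κ_B for measures supported in D. Then ρ ≼ κ_B for all measures.*

*Proof.* Let t = κ_B(μ). As long as some translate of D carries remaining mass at least √t, remove that mass. Each removed piece, once normalized, has κ_B ≤ √t. The remainder has mass m ≤ 1 and, once normalized, has κ_D ≤ √t/m. Hence ρ(μ) ≤ Ct^{c/2} + mC(√t/m)ᶜ ≤ 2Ct^{c/2}. ∎

**Corollary 3.3.** *Every admissible H has a finite symmetric subset B(H) ∋ 1 such that ρ ≼ κ_{B(H)} on H∗F, for every free group F of finite rank.*

*Proof.* Apply Proposition 3.1 and Lemma 2.1 to the Cayley graph of H. This gives the inequality on H, with B(H) a ball.

Next let H∗F act on the Bass–Serre tree of the graph of groups with one vertex H and one loop for each generator of F. Subdivide every edge into ℓ edges. Edge stabilizers are trivial, so for large ℓ Proposition 3.1 applies with δ = 1 and Δ = 10C₀. The resulting R does not depend on ℓ. If ℓ > 10R, every set {g : d(gx,y) ≤ R} lies in a translate of H. Thus ρ ≼ κ_H on H∗F, and Lemma 3.2 applies. ∎

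## 4. Deep odd fillings

**Proposition 4.1.** *Let H be admissible, B = B(H) and L = H∗F. Let 𝒫 be a family as in Section 2 with at least two members, and let Y ⊂ H be finite. For deep odd fillings:*

*(a) L̄ is admissible.*

*(b) If u ∈ Y is a nontrivial torsion element, then E(ū) is the image of E(u). Moreover every x̄ ∈ L̄ with x̄⁻¹ūx̄ ∈ Ȳ is the image of some x ∈ H with x⁻¹ux ∈ Y.*

*(c) ρ ≼ κ_{B̄} for all measures on L̄.*

*Proof.* Here "bounded" means bounded independently of the filling.

**Finite subgroups.** Choose s = O(δ) as in (H3). An *anchor* of a finite group is a vertex that it moves by at most s. Choose s′ ≥ s such that a geodesic between two anchors is moved by at most s′. Call a vertex *shallow* if its depth is at most s′, and let Δ be the constant of Lemma 2.1 for s′.

By (F2), a finite subgroup of L̄ that moves a shallow vertex a bounded distance lifts isomorphically to L. Each element lifts to the unique element with the same displacement at a chosen lift of that vertex.

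Let x, x′ be anchors of a nontrivial finite group J ≤ L̄. Then one of the following holds.

- (α) [x,x′] has no shallow vertex. Then x and x′ lie in one horoball, which is preserved by every finite group anchored at either point.
- (β) [x,x′] has a shallow vertex z, and both x and x′ are within Δ of z.

Indeed, if the bound in (β) failed, the lift of J would move two vertices at distance Δ by at most s′. Lemma 2.1 would then make it torsion-free.

**(a)** An involution would lift to L or lie in a conjugate of some P̄. Both are impossible.

If c centralizes J and x is an anchor of J, so is cx. Thus c preserves the horoball of x or moves x by at most 2Δ. There are finitely many such c.

Suppose finite subgroups J₁, J₂ meet nontrivially. Apply the dichotomy to J₁∩J₂ and anchors of J₁ and J₂. In case (α) both groups lie in a finite horoball stabilizer. In case (β) they lift to finite subgroups of L that meet nontrivially. Either way they generate a finite group.

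Each P̄ is nontrivial and has arbitrarily deep anchors in its own horoball. If L̄ were finite, the dichotomy would put an anchor of L̄ inside the horoballs of two different members of 𝒫. So L̄ is infinite. It has a nontrivial torsion element, so by the properties just proved it is non-elementary.

**(b)** Choose an anchor x_u ∈ X of ⟨u⟩. It is shallow, because the members of 𝒫 are torsion-free. By the dichotomy, a finite subgroup containing ū has an anchor within 2Δ of x̄_u. It therefore lifts to a finite subgroup containing u. This proves the first assertion.

Suppose x̄⁻¹ūx̄ = v̄ with v ∈ Y. By (F1), v is a nontrivial torsion element. Both x̄_u and x̄·x̄_v are shallow anchors of ⟨ū⟩, so they are within 2Δ of each other. Hence x̄ has a lift x in a fixed finite set, and x⁻¹ux = v by (F1). The free factor H is malnormal, so x ∈ H.

**(c)** By (a), (F3) and Lemma 2.1, Proposition 3.1 applies to X̄ with R bounded. A set {g : d(gx,y) ≤ R} lies in a translate of some P̄ if x has depth greater than 2R. Otherwise it lies in a translate of D̄, where
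$$D=\{g\in L:\ d(o,go)\le 6R\}.$$
So ρ ≼ κ_{D̄}, and D does not depend on the filling.

Let μ be supported in D̄, with lift μ̃ on D. We claim that
$$\rho_{\bar L}(\mu)^3\le\rho_L(\tilde\mu)+3\kappa(\mu)^{1/2}.\tag{2}$$
Since ρ_L(μ̃) ≼ κ_B(μ̃) ≤ κ_{B̄}(μ), this and Lemma 3.2 prove (c).

Fix a large bounded R′. Let Ω₀ ⊂ L̄³ consist of the triples whose orbit points have all pairwise Gromov products at o at most R′. The centre of such a triple is within R′ + O(δ) of o. So Ω₀ meets each L̄-orbit inside a set D̄′ω, where D′ ⊂ L is a fixed finite set. Each orbit carries a copy of the regular representation, and DD′ injects into L̄ for deep fillings. Therefore W(Ω₀) ≤ ρ_L(μ̃).

Every other triple contains a pair with Gromov product greater than R′. By (1), it suffices to show that for all a, b ∈ L̄ the set
$$Z=\{g\in\bar D:\ (ao\,|\,g^{-1}bo)_o>R'\}$$
lies in an elementary coset. For g, g′ ∈ Z, the element g′⁻¹g moves o by at most 12R and sends g⁻¹bo to g′⁻¹bo. The geodesics from o to these two points both follow [o,ao] for length R′. Hence g′⁻¹g moves the point at distance R′ along [o,ao] by O(R+δ). For R′ large, Lemma 2.1 puts Z⁻¹Z in an elementary subgroup. This proves (2). ∎

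## 5. From the regular representation to all representations

**Proposition 5.1.** *For each γ ∈ (0,1/3] there is γ′ > 0 with the following property. Let H be admissible with property (T), and let Z ⊂ H be finite. Consider a finite list of pairs (μ,N) with*
$$N\ge2,\qquad|\operatorname{supp}\mu|\le N,\qquad\rho_H(\mu)\le N^{-\gamma}.$$
*Then there are L = H∗F and 𝒫 as in Proposition 4.1, and arbitrarily deep odd fillings L̄, such that:*

- *H maps onto L̄;*
- *every element of Z has finite order in L̄;*
- *σ_{L̄}(μ) ≤ N^{−γ′} for every pair in the list.*

### 5.1 Three lemmas

Fix a δ-hyperbolic Cayley graph of H. Call V ⊂ H *Schottky* if its elements have factorizations v = a_v b_v, with |v| = |a_v| + |b_v|, such that for v, v′, v″ ∈ V with v′, v″ ≠ v,
$$|a_v^{-1}a_{v'}|\ge\Lambda,\qquad|b_vb_{v''}^{-1}|\ge\Lambda,\qquad(a_v^{-1}a_{v'}\,|\,b_vb_{v''}^{-1})_1\le2\delta.$$

By (H4), a nonempty word v₁⁻¹v₂⋯v_{2k−1}⁻¹v_{2k} with consecutive letters distinct is nontrivial: reduce it cyclically and consider its powers. Consequently, distinct reduced alternating words with the same pattern of exponents represent distinct elements.

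**Lemma 5.2.** *Every subset U of the ball of radius R contains a Schottky set of size at least c_H|U|^{1/2}/(R+1), where c_H > 0 depends only on the Cayley graph.*

*Proof.* At the cost of a factor R+1, assume all elements have the same length ℓ. We may assume ℓ ≥ 2Λ. Choose geodesic words. For 0 ≤ t ≤ ℓ−2Λ, let P_t(u) be the prefix of length t, and let S_t(u) be the suffix after the first t+2Λ letters. Let U_t be a maximal subset on which both P_t and S_t are injective, and put m = max |U_t|.

For each t, every u shares P_t or S_t with a member of U_t. Take the largest t for which u shares P_t; note that t = 0 qualifies. Then either t = ℓ−2Λ, or u shares S_{t+1} with a member of U_{t+1}. So u is determined by t, at most two such members, and at most 2Λ+1 letters. Hence the original set has at most C_H(R+1)²m² elements.

Take t with |U_t| = m. Losing a constant factor, pass to a subset on which the elements P_t(v) are pairwise more than δ apart, and likewise the elements S_t(v)⁻¹. Cut each v after t+Λ letters. Then (a_v|a_{v′})₁ < t, so
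$$|a_v^{-1}a_{v'}|>2\Lambda,\qquad(a_v^{-1}\,|\,a_v^{-1}a_{v'})_1>\Lambda.$$
Similarly |b_vb_{v″}⁻¹| > 2Λ and (b_v|b_vb_{v″}⁻¹)₁ > Λ. Since (a_v⁻¹|b_v)₁ = 0, the four-point inequality gives the last Schottky condition. ∎

**Lemma 5.3.** *For every g ≥ 3 and every prime p ≡ 1 (mod 4) there is a connected bipartite (p+1)-regular graph Θ of girth at least g, with at most p^{O(g)} edges, such that π₁Θ has a decreasing sequence of normal subgroups of odd index, with trivial intersection, whose covers are Ramanujan graphs.*

*Proof.* Let Φ be the free group of [LPS], formed by the integral quaternions congruent to 1 modulo 2 with norm a power of p, taken modulo scalars. Its Cayley graph is the (p+1)-regular tree, and an element of length k is represented by a quaternion of norm pᵏ. Let Φ_j consist of the elements of even length whose imaginary part is divisible by 3ʲ.

The quotients of the tree by the Φ_j are Ramanujan [Lu, Theorem 7.4.3]; passing to a bipartite double cover preserves this. The index of Φ_j is at most 2·3^{4j}, and Φ_j/Φ_{j′} is a 3-group for j′ ≥ j ≥ 1. A nontrivial element of Φ_j of length k satisfies pᵏ ≥ 9ʲ. Take Θ to be the quotient by Φ_j, with j least such that 9ʲ ≥ pᵍ. ∎

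**Lemma 5.4.** *Let (P_i) be a finite malnormal family of quasiconvex free subgroups of a hyperbolic group L. Let α ≠ β and t ∈ L∖P_αP_β. In L∗⟨z⟩, replace P_α by P′_α = P_α∗⟨tz⟩ and P_β by P′_β = P_β∗⟨z⟩. The new family is again malnormal and consists of quasiconvex free subgroups. Moreover t ∈ P′_αP′_β.*

*Proof.* Freeness and quasiconvexity follow from normal forms and the automorphism z ↦ tz. Also t = (tz)z⁻¹.

In the Bass–Serre tree let e be the edge from the vertex L to zL. The group acts simply transitively on positively oriented edges. Put 𝒯_α = P′_α te and 𝒯_β = P′_β e. For the unchanged members put 𝒯_i = {L}. Each P′_i is transitive on the vertices of the subtree 𝒯_i, and its stabilizer at L is P_i.

Let 1 ≠ u ∈ P′_i ∩ gP′_jg⁻¹. The unique fixed vertex or the axis of u lies in 𝒯_i ∩ g𝒯_j. After changing g within P′_i gP′_j and conjugating u, we may assume that it contains L and that g ∈ L.

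If u fixes L, we use malnormality in L. If u has an axis and i = j, a common edge gives g ∈ P′_i. It remains to exclude the case in which 𝒯_β and g𝒯_α share two edges at L. The edges at L are as follows.

| Subtree | Outgoing | Incoming |
|---|---|---|
| 𝒯_β | P_β e | P_β z⁻¹e |
| g𝒯_α | gP_α te | gP_α z⁻¹e |

Two common edges of the same kind give P_β ∩ gP_αg⁻¹ ≠ 1. One of each kind gives gP_αt ∩ P_β ≠ ∅ and gP_α ∩ P_β ≠ ∅, whence t ∈ P_αP_β. Both are excluded. ∎

### 5.2 Proof of Proposition 5.1

We may assume the list is nonempty. Otherwise add the uniform measure on a basis of a free subgroup of rank N = 64, whose regular norm is less than 1/4. Put b = ⌈6/γ⌉ and T = 2b+5. The integer M below is sufficiently large in terms of all the data.

**Step 1: decomposition into Schottky sets.** For each pair (μ,N), let k be least with N^{2γk} ≥ M⁵. Put ν = (μ̌∗μ)^{∗k}, where μ̌(g) = μ(g⁻¹). The atoms of ν are at most ρ_H(μ)^{2k} ≤ M⁻⁵. Its support has at most N^{2k} ≤ Mᵇ points and lies in a ball of radius O(log M).

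While the remaining support has at least M³ points, Lemma 5.2 gives a Schottky subset V of size M. Subtract the largest possible multiple of μ_V, which removes an atom. The final remainder has mass at most M⁻². So ν is within 2M⁻² in ℓ¹ of a convex combination
$$\nu'=\sum_V c_V\,\mu_V,\qquad|V|=M.$$

**Step 2: random labelling.** By Lemma 5.3, choose Θ of girth at least 2T+10 with at most M^{1/10} edges, where p ≥ M^{c₁} and c₁ > 0 depends only on γ. Orient its edges from one side Θ⁻ to the other side Θ⁺.

For each pair in the list take n = M^{b+1} independent copies of Θ. In each copy choose V with probability c_V, and then label the edges independently and uniformly by elements of V. An edge e with label v_e has its two halves labelled by the factors a_e and b_e of v_e.

For a non-backtracking path ω = (e₁,…,e_j), let s(ω) be the label read from the midpoint of e₁ to the midpoint of e_j. Thus s(e,f) is a_e⁻¹a_f or b_eb_f⁻¹. Let Sub(ω) be the set of elements x⁻¹y, where x and y lie within C₃δ of a geodesic from 1 to s(ω), and C₃ is a large absolute constant.

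For 2 ≤ j ≤ T+1 we have |Sub(ω)| = O(log² M). Such a path is determined by its first and last edges, so there are at most M^{1/5} of them in each copy.

*Keep* a copy if its labels are distinct and it satisfies:

- **(G1)** If e, f are adjacent edges, ω has at most four edges, and s(e,f) ∈ Sub(ω), then ω contains both e and f.

Suppose f is not on ω. Given the other labels, s(e,f) is an injective function of v_f, so it lies in Sub(ω) with probability O(log² M/M). The same holds with the roles of e and f exchanged. By a union bound, a copy is discarded with probability at most M^{−1/2}.

With probability tending to 1 we also have:

- **(G2)** If ω has T edges and lies in a kept copy, and ω′ has at most T+1 edges and lies in another copy, then s(ω) ∉ Sub(ω′).

To see this, condition on the sets V, on the other copy, and on the two end labels of ω. Among labellings with distinct labels, s(ω) determines the remaining T−2 labels. The total failure probability is therefore
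$$O\big(M^{2b+2}\cdot M^{2/5}\cdot\log^2M\cdot M^{-(T-2)}\big)=o(1).$$

Let ν_α be the uniform measure on the labels of copy α, counted with multiplicity. For a fixed pair in the list, the ν_α are independent with mean ν′. The expected ℓ¹-distance from their average to ν′ is at most (Mᵇ/n)^{1/2} = M^{−1/2}.

By Markov's inequality we can fix an outcome satisfying (G2) in which, for every pair in the list, at least n/2 copies are kept and
$$\big\|\nu-\mathbb E_\alpha\,\nu_\alpha\big\|_1\le4M^{-1/3}.\tag{3}$$
Here α runs over the kept copies belonging to that pair. From now on we use only kept copies.

**Step 3: malnormality.** A *line* in a copy is a bi-infinite non-backtracking path (e_i), together with points p_i ∈ H such that p_{i+1} = p_i s(e_i,e_{i+1}). By the Schottky conditions, (p_i) is a chain. So reading labels embeds the fundamental group of copy α as a quasiconvex free subgroup F_α ≤ H. We show that the family (F_α), over all kept copies for all pairs, is malnormal.

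Let 1 ≠ h ∈ F_α ∩ fF_βf⁻¹. The axes of h in the two universal covers give h-invariant lines (e_i,p_i) in copy α and (e′_j,p′_j) in copy β, with the same ends. If w_e labels a path from the base vertex to the midpoint of e, then
$$p_i\in F_\alpha w_{e_i},\qquad p'_j\in fF_\beta w_{e'_j}.$$
So it suffices to prove that α = β and that the two lines agree up to a shift of indices.

Let E = E(h) ≅ ℤ, the stabilizer of the two ends, and let τ: E → ℝ be the signed stable translation length. Each g ∈ E translates a geodesic joining the ends by τ(g), up to O(δ). We can therefore give each point p on a line with these ends a coordinate x(p), within O(δ) of its position along the geodesic, so that
$$x(gp)=x(p)+\tau(g)\qquad(g\in E).$$
Indeed, define x on orbit representatives and extend. Orient the lines so that x_i = x(p_i) and x′_j = x(p′_j) increase. For C₃ large,
$$x'_j\le x_i<x_{i'}\le x'_{j'}\ \Longrightarrow\ s(e_i,\dots,e_{i'})\in\operatorname{Sub}(e'_j,\dots,e'_{j'}).\tag{4}$$
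The same holds with the two lines exchanged.

The interval [x₁,x_T] either contains T consecutive x′_j, or lies in the span of T+1 consecutive x′_j. By (4) and (G2), α = β.

*Claim.* Any two lines in copy α with these ends satisfy, after a shift of indices,
$$e'_i=e_i\quad\text{and}\quad x'_{i-3}\le x_i<x'_{i+1}\qquad\text{for all }i.\tag{5}$$

By (4) and (G1), the interval [x_i,x_{i+1}] contains at most two of the x′_j. Otherwise three distinct edges would belong to {e_i,e_{i+1}}. Let j(i) be the largest j with x′_j ≤ x_i. Then 0 ≤ j(i+1)−j(i) ≤ 2, and [x_i,x_{i+1}] ⊂ [x′_{j(i)},x′_{j(i)+3}].

By (G1) again, e_i = e′_{φ(i)} with 0 ≤ φ(i)−j(i) ≤ 3. So |φ(i+1)−φ(i)| ≤ 5. The edges e_i and e_{i+1} are adjacent and the girth is large, so this difference is ±1. Its sign is constant because e_{i+2} ≠ e_i, and positive because j(i) → ∞. Shifting so that φ(i) = i proves the claim.

In particular p′_i = gp_i for a fixed g ∈ E. Let E₀ ≤ E consist of the elements that send the first line to a shift of itself. It remains to show that E₀ = E.

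Let m be the least period of (e_i). It is at least the girth, so m > 9. The group E₀ is generated by the element h₀ with h₀p_i = p_{i+m}. For g ∈ E, apply (5) to the line (e_i,gp_i). We obtain g′ ∈ gE₀ with
$$x_{i-3}+\tau(g')\le x_i<x_{i+1}+\tau(g')\qquad\text{for all }i.$$
Summing over a period gives |τ(g′)| ≤ 3τ(h₀)/m < τ(h₀)/3.

Suppose E₀ had index d ≥ 2 in E = ⟨t⟩. Then every element of the coset t^{⌊d/2⌋}E₀ would have |τ| ≥ τ(h₀)/3. Hence E₀ = E, and the family is malnormal.

**Step 4: enlarging the family and filling.** Consider the elements h ∈ Z of infinite order in turn. If E(h) meets a conjugate of a member of the family nontrivially, then by malnormality it lies in that conjugate. Otherwise add E(h) to the family, which remains malnormal.

By property (T), choose a measure θ on H with σ_H(θ) ≤ 1/n. For y ∈ Θ⁺, let w_{α,y} label a path from the base vertex to y in copy α. Apply Lemma 5.4 finitely many times. We obtain L = H∗F and a malnormal family 𝒫, in which F_α has been replaced by a free group P_α having F_α as a free factor, such that for all distinct kept copies α, β,
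$$P_\alpha P_\beta\ \supset\ \operatorname{supp}\theta\ \cup\ \{w_{\alpha,y}w_{\beta,y}^{-1}:y\in\Theta^+\}.\tag{6}$$
Every generator of F lies in some P_α.

Fill each added cyclic member by its subgroup of index 3ʲ. Since F_α is non-abelian and free, there is a retraction P_α → F_α that kills no element of a prescribed finite subset of P_α∖{1}. This is the standard fact that non-abelian free groups satisfy no nontrivial mixed identity. Let K_{P_α} be the preimage under this retraction of π₁Θ̂, where Θ̂ is a cover from Lemma 5.3.

These fillings are odd and can be made arbitrarily deep. We have P̄_α = F̄_α, so H maps onto L̄. The elements of Z have finite order in L̄.

**Step 5: the norm estimate.** Let π be a representation of L̄ without nonzero invariant vectors. Let q_α be the projection onto the P̄_α-fixed vectors, and put
$$q_{\alpha,y}=\pi(w_{\alpha,y})^{-1}q_\alpha\,\pi(w_{\alpha,y}).$$
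By (6), for α ≠ β,
$$q_\alpha\,\pi(w_{\alpha,y}w_{\beta,y}^{-1})\,q_\beta=q_\alpha q_\beta=q_\alpha\,\pi(\theta)\,q_\beta.$$
Hence ‖q_{α,y}q_{β,y}‖ ≤ 1/n.

Now let α range over the kept copies for one pair (μ,N). The norm of Σ_α q_{α,y} equals that of the operator matrix (q_{α,y}q_{β,y})_{α,β}, which is at most 2. So for a unit vector ξ,
$$\mathbb E_\alpha\|q_{\alpha,y}\xi\|\le2n^{-1/2}.\tag{7}$$

In copy α, the labels of loops of Θ̂ die in L̄. Reading labels therefore defines a map ι from the vertices of Θ̂ to L̄, with ι(y) = ι(x)v_e on each oriented edge e = (x,y). The fibre over y ∈ Θ⁺ maps uniformly onto P̄_α w_{α,y}. For unit vectors ξ, η,
$$\langle\pi(\nu_\alpha)\xi,\eta\rangle=\mathbb E_{(x,y)}\big\langle\pi(\iota(y))\xi,\ \pi(\iota(x))\eta\big\rangle,$$
where the average is over the edges of Θ̂.

The averaging operator between the two sides of Θ̂ has norm at most 2√p/(p+1) on functions of mean zero. The same holds for Hilbert-valued functions. Hence
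$$\|\pi(\nu_\alpha)\xi\|\le2p^{-1/2}+\mathbb E_{y\in\Theta^+}\|q_{\alpha,y}\xi\|.$$
Together with (3) and (7), this gives
$$\sigma_{\bar L}(\mu)^{2k}=\sigma_{\bar L}(\nu)\le2p^{-1/2}+2n^{-1/2}+4M^{-1/3}\le M^{-c_2},$$
where c₂ > 0 depends only on γ. Since N^{2k} ≤ Mᵇ, we may take γ′ = c₂/b. ∎

## 6. The construction

By [Ol], the given group has a non-elementary torsion-free hyperbolic quotient H₀ with property (T). For instance, take a common quotient with a torsion-free cocompact lattice in Sp(2,1). Fix a finite generating set of H₀. Let c be the absolute exponent in Proposition 4.1(c), and put γ = c/3.

We construct epimorphisms H₀ → H₁ → ⋯ of admissible groups, and finite symmetric sets D_k ⊂ H_k containing 1. A set keeps its name in later quotients. We maintain the condition that every element of the product set D_{k−1}² has finite order in H_k. Start with D_{−1} = {1}.

Given H_k, put B_k = B(H_k). Choose a finite symmetric set Y_k ⊂ H_k containing B_k², the ball of radius k, and E(u) for every u ∈ D_{k−1}²∖{1}. Put
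$$W_k=\{1\}\cup\{x:\ x^{-1}ux\in Y_k\text{ for some nontrivial torsion }u\in Y_k\},$$
$$D_k=Y_kW_kY_kW_kY_k.$$
The set W_k is symmetric, and it is finite because nontrivial torsion elements have finite centralizers.

The *test pairs* at stage k are:

- (μ_S, |S|), for nonempty S ⊂ D_k;
- (μ_A∗δ_g∗μ_{A′}, n²), for g ∈ D_k and n-element subsets A, A′ ⊂ D_k.

Apply Proposition 5.1 with Z = D_k² to those test pairs that satisfy its hypotheses. Take the filling deep enough for Proposition 4.1 with Y = Y_k, and call it H_{k+1}.

Let G be the direct limit. It has property (T), and it is a torsion group exhausted by the increasing sets D_k. It is infinite, since a finite limit would be finitely presented and so equal to some H_k.

Every finite subgroup of G lifts to some H_k. So by Proposition 4.1(b), each u ≠ 1 in G lies in a unique maximal finite subgroup, which we again call E(u).

For k ≥ 1, Proposition 4.1(c) gives ρ_{H_k} ≤ Cκ_{B_{k−1}}ᶜ, with C and c independent of k. Consequently every test pair (μ,N) at stage k ≥ 1 satisfies
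$$\kappa_{B_{k-1}}(\mu)\le2N^{-1/2}\ \text{ in }H_k\quad\Longrightarrow\quad\sigma_G(\mu)\preccurlyeq 1/N.\tag{8}$$
Indeed, if N exceeds an absolute constant, then ρ_{H_k}(μ) ≤ N^{−γ} and Proposition 5.1 was applied to the pair. For smaller N there is nothing to prove.

**Lemma 6.1.** *In G, let A, A′ ⊂ D_j have n elements each, and let g ∉ D_{j+1}. Then*
$$\sigma_G(\mu_A*\delta_g*\mu_{A'})\preccurlyeq1/n.$$

*Proof.* Let k ≥ j+2 be least with g ∈ D_k. Lift A and A′ to D_j ⊂ H_j, lift g to D_k ⊂ H_k, and work in H_k. There g ∉ D_{k−1}.

Let Z be a translate of B_{k−1} or of an elementary subgroup. We claim that Z contains no triple
$$w=agb,\qquad a'gb,\qquad agb'$$
with a ≠ a′ in A and b ≠ b′ in A′.

Suppose it does. Put u = a′a⁻¹ and v = b⁻¹b′. In H_{k−1} these are nontrivial torsion elements of Y_{k−1}, and E(u) ⊂ Y_{k−1}. So Proposition 4.1(b) applies to them.

- If Z = xB_{k−1}y, then x⁻¹ux and yvy⁻¹ lie in B_{k−1}² ⊂ Y_{k−1}. Hence x, y ∈ W_{k−1}.
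- If Z is an elementary coset, then u and wvw⁻¹ lie in one elementary subgroup. Hence wvw⁻¹ ∈ E(u) ⊂ Y_{k−1}, and w ∈ W_{k−1}.

In both cases g = a⁻¹wb⁻¹ ∈ D_{k−1}, a contradiction.

Thus each point of {(a,b) ∈ A×A′ : agb ∈ Z} is alone in its row or alone in its column. There are at most 2n such points, and (8) applies with N = n². ∎

Call S ⊂ G *spread* if no three of its points lie in one coset of a finite subgroup. The *level* of a finite set is the least k ≥ 0 such that it lies in a translate of D_k.

**Lemma 6.2.** *Let S be a spread set of level k ≥ 1. Either σ_G(μ_S) ≼ 1/|S|, or S has a subset of smaller level with more than |S|^{1/2} points.*

*Proof.* Translate S into D_k and lift it to D_k ⊂ H_k. Elementary subgroups of H_k have finite image in G, so each elementary coset contains at most two points of the lift. If the second alternative fails, each translate of B_{k−1} ⊂ D_{k−1} contains at most |S|^{1/2} points. Apply (8). ∎

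**Proof of Theorem 1.** Fix ε > 0. We first bound the size of spread sets S for which there are a representation π without nonzero invariant vectors and unit vectors ξ, η with
$$\operatorname{Re}\langle\pi(s)\xi,\eta\rangle\ge\varepsilon\qquad\text{for all }s\in S.$$

Suppose there are arbitrarily large such sets. Every nonempty subset S′ of one of them has σ_G(μ_{S′}) ≥ ε. Apply Lemma 6.2 repeatedly. For each r we obtain such sets S₀ ⊃ S₁ ⊃ ⋯ ⊃ S_r, with the level dropping by at least two at each step.

For i < r, write S_{i+1} ⊂ xD_jy, where j is the level of S_{i+1}. Choose g_i ∈ S_i∖xD_{j+1}y. The g_i are distinct. If A and A′ are n-element subsets of {g_l : l > i}, then
$$Ag_i^{-1}A'=x\,(x^{-1}Ay^{-1})\,(x^{-1}g_iy^{-1})^{-1}\,(x^{-1}A'y^{-1})\,y.$$
Since D_{j+1} is symmetric, Lemma 6.1 gives
$$\|\pi(\mu_A)\,\pi(g_i)^*\,\pi(\mu_{A'})\|\preccurlyeq1/n.$$

Let r → ∞ and pass to a Hilbert space ultraproduct. We obtain unitaries U₀, U₁, … and unit vectors ξ, η with Re⟨U_iξ,η⟩ ≥ ε. Write U_A for the average of the U_l over l ∈ A. Then
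$$\|U_AU_i^*U_{A'}\|\preccurlyeq1/n\qquad\text{for all $n$-element sets }A,A'\subset\{i+1,i+2,\dots\}.\tag{9}$$

Let Q be a cluster point of (U_i) in the weak operator topology. Every convex weak neighbourhood of Q contains infinitely many U_l, so it contains some U_A as in (9). Norm balls are weakly closed, and multiplication is separately weakly continuous. Taking limits in A and then in A′ gives ‖QU_i\*Q‖ ≼ 1/n for every n.

Hence QU_i\*Q = 0 for all i, so QQ\*Q = 0 and Q = 0. This contradicts Re⟨Qξ,η⟩ ≥ ε, and the bound follows.

Now let Σ = {g : |⟨π(g)ξ,η⟩| ≥ ε}. Apply the bound with ε/2 to the four vectors ±η, ±iη. Spread subsets of Σ then have at most m points, where m depends only on ε.

Take a maximal spread subset S ⊂ Σ. Every other point of Σ lies in a coset of a finite subgroup together with two distinct points s, s′ ∈ S, and hence lies in sE(s⁻¹s′). So Σ is covered by at most m² cosets of finite subgroups. ∎

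**Proof of Corollary 2.** For (1), apply Theorem 1 to the Koopman representation on functions of mean zero.

For (2), mixing along an infinite set implies ergodicity, and so mixing. If an action is rigid, the orthogonal complement of the invariant functions must be zero, so the action is trivial.

For (3), every matrix coefficient of G has a limit at infinity. Every infinite set carries a bounded function with no such limit.

For (4), all proper subgroups of G are finite by [CCLTV, §3]. A proper normal subgroup thus has a centralizer of finite index, so it is central. A nontrivial central element would lift to a central element of some H_k, and admissible groups have trivial centre. ∎
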